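\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Hac{\mathcal H_{ac}}
\def\one{\mathbf 1}
\def\ep{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\centerline{\bf Local time of a quantum system with an arbitrary central force}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The parameter $t$ in $e^{-itH}$ is usually identified with mechanical time through the relation $x/t\sim p/\mu$, which presupposes a decaying interaction. We prove a law that replaces this relation for central potentials with no decay, smoothness or boundedness at infinity. In every absolutely continuous state, the particle leaves the ball of radius $R$ when $t$ reaches the stationary dwell time of that ball. For a bounded potential with a density of states $N$, it follows that the asymptotic velocity exists and has modulus $1/(\pi N'(H))$. This covers central potentials that tend to zero arbitrarily slowly. It also gives strong ballistic transport on the absolutely continuous subspace of bounded ergodic operators in one dimension. Without central symmetry, decay of the potential is not sufficient.
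\end{abstract}

\section{Introduction}

A closed quantum system comes with a unitary group $e^{-itH}$ before any meaning is given to $t$. Following \cite{K}, Kitada, Jekni\'c-Dugi\'c, Arsenijevi\'c and Dugi\'c \cite{KJAD} call $t$ the \emph{local time} of the system. They justify the name by their Theorem 1: for a localized scattering state $\psi$ of two particles with reduced mass $\mu$,
\begin{equation}\label{old}
\Big\|\Big(\frac{x}{t_m}-\frac p\mu\Big)e^{-it_mH}\psi\Big\|\to0
\quad\text{along some sequence }t_m\to\infty .
\end{equation}
They assume that there is no singular continuous spectrum, so their scattering states lie in the absolutely continuous subspace $\Hac$.

Two problems remain if local time is to belong to general closed systems. First, does \eqref{old} survive when the potential merely tends to zero? Second, when the potential does not decay, which time-independent quantity takes the place of $\mu x/p$?

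For the first problem, Enss \cite{E} obtained the full limit $t\to\infty$ for short-range potentials plus a long-range part with $V\to0$ and $x\cdot\nabla V\to0$. The $N$-body theory \cite{DG} also requires decay of the forces. In one dimension, wave operators are known for rough potentials in $L^q$, $q<2$ \cite{CK}, and for Jacobi matrices under a condition somewhat stronger than square summability \cite{DY}.

For the second problem, the asymptotic velocity has been constructed for periodic potentials \cite{AK}, for rapidly approximable limit-periodic ones \cite{Y,GS}, and for smoothly reducible quasiperiodic ones \cite{GK}. The speed $1/(\pi N')$ appears in \cite{GK}. Mahapatra and Chowdhury found the limiting distribution of the speed for a finite-band Szeg\H o class (we rely on the account in \cite[Section 1.3]{CL}). For general potentials the known results are inequalities: time-averaged bounds \cite{L,KKL}, and the recent theorem of Chen and Li \cite{CL} that absolutely continuous states of Jacobi matrices escape at \emph{some} positive speed at all large times. Which forms of ballistic transport follow from absolute continuity in one dimension is Open Question 4 of \cite{DMY}.

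We solve both problems for central forces. Sections 2 and 3 supply the stationary theory. Section 4 contains the main result, an asymptotic identity between position and dwell time for arbitrary potentials. Sections 5--7 derive the asymptotic velocity from it, and Section 8 shows that the symmetry cannot simply be dropped. The stationary input is the universality theorem of Eichinger, Luki\'c and Simanek \cite{ELS}, which describes eigenfunctions on microscopic energy intervals. The new step is to assemble these intervals into a statement about a fixed state at each large time.

\section{Two-particle system}

We separate the center of mass and take $\hbar=2\mu=1$, so that $p/\mu=2p$. We write $\psi_t=e^{-itH}\psi$ and $B(t)=e^{itH}Be^{-itH}$. For a central force, the Hamiltonian is a direct sum of radial operators
\begin{equation}\label{H}
H=-\frac{d^2}{dr^2}+V(r)\quad\text{in }L^2(0,\infty),
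\end{equation}
where $V$ includes the centrifugal term. Until the end of Section 5 we assume only the following. The potential is real, locally integrable on $(0,\infty)$ and in the limit point case at infinity. A self-adjoint boundary condition is imposed at $0$ if needed. The operator on $(0,1)$, with a Dirichlet condition at $1$, has discrete spectrum.

For a solution $y$ of $-y''+Vy=zy$, the capital letter $Y=(y,y')$ denotes its Cauchy data. Put $X\wedge Y=X_1Y_2-X_2Y_1$. Solutions with energies $z_1,z_2$ satisfy Green's identity
\begin{equation}\label{green}
(Y^{(1)}\wedge Y^{(2)})'=(z_1-z_2)\,y^{(1)}y^{(2)} .
\end{equation}

We use the following facts from Weyl theory \cite{KST}. There are solutions $\vartheta(r,z)$ and $\varphi(r,z)$, real entire in $z$, such that $\vartheta\varphi'-\vartheta'\varphi=1$ and $\varphi$ lies in the domain of $H$ near $0$. For $\Im z>0$, the solution square integrable at infinity is $\vartheta+m(z)\varphi$. Let $S$ be the set of real $E$ at which $m$ has a finite nontangential limit $m(E)$ with $\Im m(E)>0$. The expansion in $\varphi$ diagonalizes $H$, and the absolutely continuous part of its spectral measure is $\pi^{-1}\one_S\Im m\,dE$.

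For $E\in S$, the outgoing wave with unit current is
\[
u(r,E)=\frac{\vartheta(r,E)+m(E)\varphi(r,E)}{\sqrt{2\Im m(E)}},\qquad \overline U\wedge U=i .
\]
In these terms the expansion is the unitary map
\begin{equation}\label{exp}
\mathcal W:L^2(S,dE)\to\Hac,\qquad
(\mathcal Wf)(r)=\sqrt{2/\pi}\int_S f(E)\Im u(r,E)\,dE ,
\end{equation}
which carries multiplication by $E$ to $H$.

\begin{definition}
For $R\ge1$, the \emph{dwell time} and the corresponding operator on $\Hac$ are
\[
\tau(R,E)=\int_1^R|u(r,E)|^2dr,\qquad T_R=\tau(R,H).
\]
\end{definition}

This is stored probability divided by current, as in Smith's collision theory \cite{Sm}. It is defined by the stationary equation alone. For $V=0$ it equals $(R-1)/(2\sqrt E)$. In general $\tau(R,E)\to\infty$ as $R\to\infty$, since otherwise $u$ and $\bar u$ would be independent solutions square integrable at infinity.

\section{Dwell time and the phase of the outgoing wave}

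Fix $E\in S$. Write a solution with energy $E+\zeta$ as $Y=\alpha U+\beta\overline U$, where $U=U(r,E)$. Then \eqref{green} gives
\begin{equation}\label{sys}
\binom\alpha\beta'=i\zeta\begin{pmatrix}|u|^2&\bar u^2\\-u^2&-|u|^2\end{pmatrix}\binom\alpha\beta,
\qquad
(|\alpha|^2-|\beta|^2)'=-2\Im\zeta\,|y|^2 .
\end{equation}
Let $\mathsf M(R,\zeta)$ be the propagator of this system from $1$ to $R$. Its determinant is $1$. If its first column is $(\alpha,\beta)$, its second is $(\beta^\#,\alpha^\#)$, where $\alpha^\#(\zeta)=\overline{\alpha(\bar\zeta)}$.

The next lemma is a form of \cite[Theorem 1.8]{ELS}. We include a short direct proof.

\begin{lemma}\label{rot}
As $R\to\infty$, $\mathsf M(R,\zeta/\tau(R,E))\to\operatorname{diag}(e^{i\zeta},e^{-i\zeta})$ locally uniformly in $\zeta\in\C$.
\end{lemma}

\begin{proof}
By Gronwall's inequality these entire functions are bounded by $e^{2|\zeta|}$, so they form a normal family. Let $(a,b)$ be the first column of a limit point. By \eqref{sys}, $a(0)=1$, $a'(0)=i$, $b(0)=0$, and $|b|\le|a|$ for $\Im\zeta\le0$.

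For $\Im\zeta>0$, put $z=E+\zeta/\tau$ and $y=(\vartheta+m(z)\varphi)/\sqrt{2\Im m(E)}$. The coordinates of $y$ at $r=1$ tend to $(1,0)$, so those at $r=R$ tend to $(a,b)$. They satisfy $|\alpha|^2-|\beta|^2=2\Im z\int_R^\infty|y|^2\ge0$. Hence $|b|\le|a|$ on all of $\C$.

Liouville's theorem, applied to $b/a$, gives $b=0$. Then $aa^\#=1$, so $a$ is a zero-free function of exponential type. Thus $a=e^{i\zeta}$.
\end{proof}

Let $N_R$ be the counting measure of the Dirichlet eigenvalues on $(1,R)$. Call a compact set $K\subset S$ \emph{regular} if $m|_K$ is continuous. By Lusin's theorem, regular sets exhaust $S$ up to a null set.

\begin{lemma}\label{blocks}
Let $K$ be regular and $R_n\to\infty$. There are $A_n\to\infty$, $\ep_n\to0$ and, for each large $n$, finitely many disjoint intervals
\[
I_j=[E_j,E_j+A_n/\tau_j),\qquad E_j\in K,\quad\tau_j=\tau(R_n,E_j),
\]
with the following properties.
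\begin{itemize}
\item[(a)] $|K\setminus\bigcup I_j|\le\ep_n$, $|I_j|\le\ep_n$ and $|I_j\setminus K|\le\ep_n|I_j|$.
\item[(b)] For $E\in I_j\cap K$ we have $|\tau(R_n,E)/\tau_j-1|\le\ep_n$ and
\[
U(R_n,E)=\big(e^{i\tau_j(E-E_j)}+d_1\big)U(R_n,E_j)+d_2\overline{U(R_n,E_j)},\qquad|d_1|+|d_2|\le\ep_n .
\]
\item[(c)] $N_{R_n}(I_j)\ge A_n/\pi-2$.
\end{itemize}
\end{lemma}

\begin{proof}
First fix $A$ and a density point $E$ of $K$. Put $\tau=\tau(R_n,E)$ and $I=[E,E+A/\tau)$. Then $|I|\to0$ and $|I\setminus K|/|I|\to0$.

For $0\le\zeta<A/\tau$, let $y$ be the solution with energy $E+\zeta$ and $Y(1)=U(1,E)$. By Lemma \ref{rot}, its coordinates at $R_n$ are $\alpha=e^{i\tau\zeta}+o(1)$ and $\beta=o(1)$. Differentiating the integrated form of \eqref{green} in the energy gives
\[
\int_1^{R_n}|y|^2=-i(\bar\alpha\,\partial_\zeta\alpha-\bar\beta\,\partial_\zeta\beta)=\tau(1+o(1)).
\]
If $E+\zeta\in K$, continuity of $m|_K$ gives $u(\cdot,E+\zeta)=c_1y+c_2\bar y$ with $(c_1,c_2)\to(1,0)$. All errors are uniform in $\zeta$. This is (b) for $I$, with an error tending to zero.

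Choose $c\ne0$ with $\Im(cU(1,E))=(0,1)$. Then $\Im(cy)$ is the solution vanishing at $1$. Its value at $R_n$ is $|cu(R_n,E)|\,(\sin(\tau\zeta+\theta_n)+o(1))$ for some $\theta_n$. Counting sign changes gives (c) for $I$ and large $n$.

These statements hold for almost every $E\in K$ and every integer $A$. Egorov's theorem and a diagonal choice give $A_n\to\infty$, $\ep_n\to0$ and compact $K_n\subset K$ with $|K\setminus K_n|\le\ep_n$, such that they hold with $A=A_n$ and error $\ep_n$ for all $E\in K_n$. Take $E_1=\min K_n$, and let $E_{j+1}$ be the least point of $K_n$ not yet covered. The process stops because $\tau(R_n,\cdot)$ is bounded on $K$.
\end{proof}

\section{Local time and its stationary clock}

Let $\chi_R$ be multiplication by the indicator of $\{r<R\}$. We denote spectral projections by $\one\{\cdots\}$.

\begin{theorem}\label{main}
Let $\psi\in\Hac$, and let $F$ be continuous on $[0,\infty]$ with $F(1)=0$. Then
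\begin{equation}\label{law}
\lim_{t\to\pm\infty}\ \sup_{R\ge1}\ \big\|\big(\chi_R-\one\{T_R>|t|\}\big)F(T_R/|t|)\,\psi_t\big\|=0 .
\end{equation}
In particular, for every $\epsilon>0$ and uniformly in $R$,
\begin{equation}\label{law2}
\big\|\big(\chi_R-\one\{T_R>|t|\}\big)\psi_t\big\|\le\big\|\one\{|T_R-|t||\le\epsilon|t|\}\psi\big\|+o(1).
\end{equation}
\end{theorem}

Thus ``the particle is inside the ball'' and ``the dwell time of the ball has not elapsed'' become the same projection, except at energies for which that time is just elapsing. The theorem passes to direct sums, with $T_R$ defined in each summand. It therefore applies to the two-body problem with a central force.

The proof uses the Hilbert transform $\mathcal Cg(E)=\mathrm{p.v.}\int g(E')(E-E')^{-1}dE'$. It is bounded on $L^2(\R)$ and multiplies $e^{i\lambda E}$ by $-i\pi\sgn\lambda$.

\begin{lemma}\label{hilb}
For each $\delta>0$ there is $D$ with the following property. If $I_j$ are finitely many disjoint bounded intervals, $\lambda_j\in\R$, $|\lambda_j||I_j|\ge D$ and $e_j=\one_{I_j}e^{i\lambda_jE}$, then for all coefficients $c_j$
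\[
\Big\|\sum c_j(\mathcal C+i\pi\sgn\lambda_j)e_j\Big\|\le\delta\Big\|\sum c_je_j\Big\| .
\]
\end{lemma}

\begin{proof}
Given $\eta>0$, choose $b_0\in C_c^\infty(0,1)$ with $\|\one_{[0,1]}-b_0\|\le\eta$. Then choose a Schwartz function $b$, with Fourier transform supported in some $(-D,D)$, such that $|b(s)-b_0(s)|\le\eta/(1+s^2)$. Let $b_{0j}$ and $b_j$ be their affine rescalings from $[0,1]$ to $I_j$, and put $Q=\|\sum c_je_j\|$.

Replacing each $\one_{I_j}$ by $b_{0j}$ changes $\sum c_je_j$ by at most $\eta Q$. If $w\in L^2$ has Hardy--Littlewood maximal function $w^*$, then
\[
\sum|c_j|\int|w||b_j-b_{0j}|\le C\eta\sum|c_j||I_j|\inf_{I_j}w^*\le C\eta Q\|w^*\|\le C'\eta Q\|w\| .
\]
So replacing $\one_{I_j}$ by $b_j$ costs $O(\eta)Q$, and the same holds for the coefficients $c_j\sgn\lambda_j$. Finally, $\mathcal C+i\pi\sgn\lambda_j$ annihilates $b_je^{i\lambda_jE}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
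\emph{Reductions.} By complex conjugation we may take $t>0$. By approximation and linearity we may assume that $\psi=\mathcal Wf$, where $f$ is continuous on a regular set $K$ and zero elsewhere, and that $F$ is supported either in $[0,1-\epsilon]$ or in $[1+\epsilon,\infty]$, with $0<\epsilon<1$. It suffices to consider sequences $t_n\to\infty$ and $R_n$, with $R_n$ either bounded or tending to infinity.

Suppose $R_n\le R_0$. Then $F(T_{R_n}/t_n)\psi\to F(0)\psi$ and $\one\{T_{R_n}>t_n\}\psi\to0$. Also $\chi_{R_0}\psi_t\to0$, because $\chi_{R_0}\mathcal W\one_K$ is Hilbert--Schmidt. This proves the claim in that case.

Now let $R_n\to\infty$ and take the intervals of Lemma \ref{blocks}. We drop the index $n$ from $R$ and $t$. Put
\[
c_j=f(E_j)F(\tau_j/t),\qquad h=e^{-itE}\sum c_j\one_{I_j},\qquad g=\one_Kh .
\]
The function $F$ is uniformly continuous in the logarithm of its argument. Hence (a) and (b) give $\|F(T_R/t)\psi_t-\mathcal Wg\|\to0$ and $\|g\|^2=\sum|c_j|^2|I_j|+o(1)$. We shall prove
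\begin{equation}\label{goal}
\|\chi_R\mathcal Wg\|^2=\sum_{j:\,\tau_j>t}|c_j|^2|I_j|+o(1).
\end{equation}
This gives $\chi_R\mathcal Wg\to0$ for the first kind of $F$ and $(1-\chi_R)\mathcal Wg\to0$ for the second, which is \eqref{law}.

\emph{A bound on the Cauchy data.} Put $\Phi(E)=\sqrt{2/\pi}\,\Im U(R,E)\in\R^2$. By \eqref{green} and \eqref{exp}, the compression $B$ of $\mathcal W^*\chi_R\mathcal W$ to $L^2(K)$ has the bounded kernel
\begin{equation}\label{ker}
\frac{\Phi(E)\wedge\Phi(E')}{E-E'} .
\end{equation}
Since $\|B\|\le1$, the commutator $[E,B]$ has norm at most $\operatorname{diam}K$. Its kernel is $\Phi(E)\wedge\Phi(E')$. So its rank is at most two, and its squared Hilbert--Schmidt norm is $2\det\Gamma$, where $\Gamma=\int_K\Phi\Phi^{\mathsf T}dE$. Therefore $\det\Gamma\le(\operatorname{diam}K)^2$. Diagonalizing $\Gamma$ and rescaling the axes, we find $G=G_n\in SL(2,\R)$ with
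\begin{equation}\label{gauge}
\int_K|G\Phi|^2dE\le2\operatorname{diam}K+1 .
\end{equation}
Replacing $\Phi$ by $G\Phi$ leaves \eqref{ker} unchanged. This is why no bound on $V$ is needed.

Put $X_j=GU(R,E_j)$ and $\xi_j(E)=e^{i\tau_j(E-E_j)}X_j$, so that $\bar\xi_j\wedge\xi_j=i$. By (b),
\[
G\Phi=\sqrt{2/\pi}\,\Im\xi_j+O(\ep_n|X_j|)\quad\text{on }I_j\cap K .
\]
Moreover $\int_{I_j}|\Im\xi_j|^2=(\frac12+O(A_n^{-1}))|X_j|^2|I_j|$. Together with (a) and \eqref{gauge}, this shows that $\sum|X_j|^2|I_j|$ is bounded in $n$. Consequently
\[
\|gG\Phi-Z\|_{L^2(\R)}\to0,\qquad Z=\frac{h}{i\sqrt{2\pi}}\sum\one_{I_j}(\xi_j-\bar\xi_j),
\]
and the two sums that make up $Z$ are bounded in $L^2$.

\emph{Evaluation.} By \eqref{ker} and the boundedness of $\mathcal C$,
\[
\|\chi_R\mathcal Wg\|^2=\int\overline{gG\Phi}\wedge\mathcal C(gG\Phi)\,dE=\int\overline Z\wedge\mathcal CZ\,dE+o(1).
\]
On $I_j$, the functions $h\xi_j$ and $h\bar\xi_j$ have frequencies $\tau_j-t$ and $-\tau_j-t$. If $c_j\ne0$, both have modulus at least $\epsilon\tau_j/2$, and $\tau_j|I_j|=A_n\to\infty$. With $\sigma_j=\sgn(\tau_j-t)$, Lemma \ref{hilb} gives
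\[
\mathcal CZ=\frac{-i\pi h}{i\sqrt{2\pi}}\sum\one_{I_j}(\sigma_j\xi_j+\bar\xi_j)+o(1)\quad\text{in }L^2 .
\]
The main term of $\overline Z\wedge\mathcal CZ$ on $I_j$ is therefore
\[
\frac i2|c_j|^2(\xi_j-\bar\xi_j)\wedge(\sigma_j\xi_j+\bar\xi_j)=\frac{1+\sigma_j}2|c_j|^2 .
\]
This proves \eqref{goal}. For \eqref{law2}, take $0\le F\le1$ with $F=1$ outside $[1-\epsilon,1+\epsilon]$, and note that a difference of two orthogonal projections has norm at most one.
\end{proof}

\section{Dwell time and the density of states}

We next compute the dwell time by counting eigenvalues. For a locally finite measure $N$, let $N'$ be the density of its absolutely continuous part.

\begin{theorem}\label{dos}
Suppose that $R_n,\Lambda_n\to\infty$ and $N_{R_n}/\Lambda_n\to N$ vaguely. Then $\tau(R_n,\cdot)/\Lambda_n\to\pi N'$ in measure on bounded subsets of $S$.
\end{theorem}

Such asymptotics are known for Christoffel functions of regular measures \cite{MNT,Si} and of ergodic Jacobi matrices \cite{ALS}. We follow Simon's scheme \cite[Section 14]{Si} of combining a pointwise lower bound with an integrated upper bound.

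\begin{proof}
\emph{Lower bound.} Fix $E\in S$ at which $N$ is differentiable. For $\eta>0$, let $y_\eta$ be the solution with energy $E+i\eta$ and data $(0,1)$ at $r=1$. By \eqref{sys},
\[
(|\alpha|^2+|\beta|^2)'=2\eta|u|^2(|\beta|^2-|\alpha|^2),
\]
so $|y_\eta(r)|^2\le C_E|u|^2e^{2\eta\tau(r,E)}$. Hence
\begin{equation}\label{up}
q(\eta):=\eta^2\int_1^R|y_\eta|^2\le C_E\,\eta\,e^{2\eta\tau(R,E)} .
\end{equation}
By \eqref{green}, $q(\eta)/|y_\eta(R)|^2=\eta\Im(-y_\eta'(R)/y_\eta(R))$. This is nondecreasing in $\eta$, because $-y'(R)/y(R)$ is a Herglotz function of the energy. Further, $y(R)$ is an entire function of the energy of order less than one, whose zeros are the Dirichlet eigenvalues. Its Hadamard product gives, for $0<\eta'<\eta$,
\[
\log q(\eta)\ge\log q(\eta')+\int\log\frac{(E-\lambda)^2+\eta^2}{(E-\lambda)^2+\eta'^2}\,dN_R(\lambda).
\]
The integrand is continuous and positive, and $q(\eta')$ increases with $R$. Divide by $\Lambda_n$, use \eqref{up}, and let first $n\to\infty$ and then $\eta'\to0$:
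\begin{align*}
\liminf_n\frac{\tau(R_n,E)}{\Lambda_n}&\ge\frac1{2\eta}\int\log\Big(1+\frac{\eta^2}{(E-\lambda)^2}\Big)dN(\lambda)\\
&=\int_0^\infty\frac{N([E-\eta s,E+\eta s])}{\eta s}\,\frac{ds}{1+s^2}.
\end{align*}
Letting $\eta\to0$ and using Fatou's lemma, we get $\liminf\tau(R_n,E)/\Lambda_n\ge\pi N'(E)$.

\emph{Upper bound.} Let $K$ be regular and null for the singular part of $N$. Such sets still exhaust $S$. With the intervals of Lemma \ref{blocks}, put $w_n=\one_{K\cap\bigcup I_j}\tau(R_n,\cdot)/\Lambda_n$. By (b) and (c),
\[
\int_Kw_n\le(1+\ep_n)\sum_j\frac{A_n}{\Lambda_n}\le(\pi+o(1))\frac{N_{R_n}(\bigcup I_j)}{\Lambda_n}.
\]
The intervals lie within distance $\ep_n$ of $K$, so $\limsup\int_Kw_n\le\pi N(K)=\int_K\pi N'$. By the lower bound, (a) and dominated convergence, $(\pi N'-w_n)_+\to0$ in $L^1(K)$. The two facts give $w_n\to\pi N'$ in $L^1(K)$, and (a) finishes the proof.
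\end{proof}

\begin{corollary}\label{speed}
Let $c>0$, $|t_n|\to\infty$ and $R_n=c|t_n|$, and suppose that $N_{R_n}/R_n\to N$ vaguely. Put $v=1/(\pi N')\in(0,\infty]$. Then for $\psi\in\Hac$,
\begin{equation}\label{sp}
\limsup_n\big\|(\chi_{c|t_n|}-\one\{v(H)<c\})\psi_{t_n}\big\|\le\|\one\{v(H)=c\}\psi\| .
\end{equation}
\end{corollary}

\begin{proof}
By Theorem \ref{dos}, $F(T_{R_n}/|t_n|)\to F(c/v(H))$ strongly for every continuous $F$ on $[0,\infty]$. If $F(1)=0$, this also applies to $F\one_{(1,\infty]}$. So \eqref{law} shows that the left side of \eqref{sp} vanishes for the vectors $F(c/v(H))\psi$. These approximate $\one\{v(H)\ne c\}\psi$.
\end{proof}

We say that $V$ \emph{has density of states $N$} if $N_R/R\to N$ vaguely. In that case the right side of \eqref{sp} vanishes for all but countably many $c$. Uniform approximation by step functions then gives
\begin{equation}\label{rad}
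\big\|\big(f(r/|t|)-f(v(H))\big)\psi_t\big\|\to0\qquad(t\to\pm\infty,\ f\in C_c(0,\infty)),
\end{equation}
with $f(\infty)=0$. For $V$ bounded on $(1,\infty)$, the family $N_R/R$ is vaguely precompact, so \eqref{sp} also gives an exact criterion. The distribution of $r/|t|$ converges for every $\psi\in\Hac$ if and only if all limit points of $N_R/R$ have the same density almost everywhere on $S$.

\section{Velocity of the two-particle system}

We return to $L^2(\R^3)$ and consider
\[
H=-\Delta+V(|x|)+W(x),\qquad V\in L^\infty(0,\infty),\quad W\in L^1(\R^3)\cap L^2(\R^3),
\]
with $V$ and $W$ real. The term $W$ need not be central, and it allows Coulomb singularities. We write $H^1$, $H^2$ for the Sobolev spaces.

\begin{theorem}\label{two}
Suppose that $V$ has density of states $N$.
\begin{itemize}
\item[(i)] For each sign there is a triple $v^\pm$ of commuting self-adjoint operators in $\Hac$, commuting with $H$, such that
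\[
\lim_{t\to\pm\infty}f(x(t)/t)\psi=f(v^\pm)\psi,\qquad|v^\pm|=\frac1{\pi N'(H)},
\]
for all $\psi\in\Hac$ and all bounded continuous $f$. The operator $|v^\pm|$ has trivial kernel.
\item[(ii)] If $\psi\in\Hac\cap H^1$, then $t^{-1}\int_0^t2p(s)\psi\,ds\to v^\pm\psi$. If also $|x|\psi\in L^2$, then $x(t)\psi/t\to v^\pm\psi$.
\item[(iii)] If $V(r)\to0$, the hypothesis holds automatically and $|v^\pm|=2\sqrt H$. For $\psi\in\Hac\cap H^1$ with $|x|\psi\in L^2$,
\begin{equation}\label{new}
\lim_{t\to\pm\infty}\Big\|\Big(\frac{|x|}{|t|}-\frac{|p|}\mu\Big)\psi_t\Big\|=0,\qquad
\lim_{T\to\infty}\frac1T\int_{1\le|t|\le T}\Big\|\Big(\frac xt-\frac p\mu\Big)\psi_t\Big\|^2dt=0 .
\end{equation}
\end{itemize}
\end{theorem}

By \eqref{new}, relation \eqref{old} holds along a set of times of density one, with no rate of decay and no derivative of $V$. The other two assertions of Theorem 1 in \cite{KJAD}, local decay and $(g(H)-g(-\Delta))\psi_t\to0$ for $g\in C_c(\R)$, hold in case (iii) for the full limit. Indeed, $V+W$ is relatively compact and $\psi_t\to0$ weakly.

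\begin{proof}
(i) Identify $L^2(\R^3)$ with $L^2(0,\infty)\otimes L^2(S^2)$. Let $h_\ell=-d^2/dr^2+\ell(\ell+1)r^{-2}+V$ be the partial wave operators, and put $\tilde H=h_0\otimes I$. This operator commutes with $\omega=x/|x|$.

By the Kuroda--Birman theorem \cite[Theorem XI.9]{RS}, wave operators exist and are complete when the resolvents differ by a trace class operator. This applies to $H$ and $H-W$, since $|W|^{1/2}$ times either resolvent is Hilbert--Schmidt. It also applies to $h_\ell$ and $h_0$. To see this, insert a Dirichlet condition at $r=1$, which changes each resolvent by rank one. On $(0,1)$ both resolvents are trace class. On $(1,\infty)$, $r^{-1}$ times either resolvent is Hilbert--Schmidt. Summing over partial waves and composing, we obtain unitary maps
\[
\Omega^\pm=\mathop{\text{s-lim}}_{t\to\pm\infty}e^{itH}e^{-it\tilde H}:\Hac(\tilde H)\to\Hac(H).
\]

Choose a radial $\theta\in C_c^\infty(\{|x|<2\})$ with $0\le\theta\le1$ and $\theta=1$ for $|x|\le1$, and put $\theta_R=\theta(x/R)$. For $\psi\in H^1$ and $R\ge1$ we have $\|[H,\theta_R]\psi_s\|\le C/R$. Therefore
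\begin{equation}\label{max}
\|\one_{|x|\ge2R}\psi_s\|\le\|\one_{|x|\ge R}\psi\|+C|s|/R .
\end{equation}
Transferring \eqref{sp} by $\Omega^\pm$ and comparing with \eqref{max} gives $\|\one\{v(H)>c\}\psi\|\le C'/c$. Thus $v(H)$ is finite. It has trivial kernel because $N'<\infty$ almost everywhere.

Define $v^\pm=\pm\Omega^\pm v(\tilde H)\,\omega\,(\Omega^\pm)^*$. Formula \eqref{rad} proves (i) for $f=f_1(|x|)f_2(\omega)$ with $f_1\in C_c(0,\infty)$ and $f_2\in C(S^2)$. The Stone--Weierstrass theorem extends it to $C_c(\R^3\setminus\{0\})$. The spectral measure of $v^\pm$ is carried by $\R^3\setminus\{0\}$, so (i) follows for all bounded continuous $f$.

(ii) The operators $P_t=t^{-1}\int_0^t2p(s)\,ds$ are uniformly bounded from $H^1$ to $L^2$, and $v^\pm$ is closed. We may thus assume that $\psi$ has bounded energy support, so that $\psi_s$ is bounded in $H^2$. Put $x_R=x\theta_R$. Then
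\[
\|(i[H,x_R]-2p)\psi_s\|\le C\|\one_{|x|\ge R}\nabla\psi_s\|+C/R .
\]
Integration by parts gives
\[
\|\one_{|x|\ge R}\nabla\psi_s\|^2\le\int(1-\theta_{R/2})|\nabla\psi_s|^2\le C\|\one_{|x|\ge R/2}\psi_s\| .
\]
Take $R=M|t|$, integrate in $s$ and use \eqref{max}:
\[
\limsup_{t\to\pm\infty}\big\|P_t\psi-t^{-1}(x_R(t)-x_R)\psi\big\|\le CM^{-1/2}.
\]
Here $x_R\psi/t\to0$ by dominated convergence, and $x_R(t)\psi/t\to v^\pm\theta(v^\pm/M)\psi$ by (i). The last vectors are therefore bounded in $M$, so $\psi$ is in the domain of $v^\pm$. Letting $M\to\infty$ gives $P_t\psi\to v^\pm\psi$. If $|x|\psi\in L^2$, letting $R\to\infty$ at fixed $t$ gives $x(t)\psi=x\psi+tP_t\psi$, which proves the second assertion.

(iii) At energy $k^2>0$, the Pr\"ufer angle satisfies $\gamma'=k-k^{-1}V\sin^2\gamma$. Hence $\gamma(R)/R\to k$, and oscillation theory gives $N((-\infty,k^2])=k/\pi$. As the essential spectrum is $[0,\infty)$, we obtain $|v^\pm|=2\sqrt H$.

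Relative compactness gives $\|p\psi_t\|^2\to\|\sqrt H\psi\|^2$. It also gives $g(|p|(t))\psi\to g(\sqrt H)\psi$ for compactly supported continuous $g$, and hence for bounded continuous $g$.

Suppose in general that $B_t,B\ge0$, that $g(B_t)\psi\to g(B)\psi$ for all bounded continuous $g$, and that $\|B_t\psi\|\to\|B\psi\|$. Then $B_t\psi\to B\psi$: take $g(a)=\min(a,M)$ and use $(a-g(a))^2\le a^2-g(a)^2$. This applies to $2|p|(t)$ and, by (i) and (ii), to $|x|(t)/|t|$. Both have the limit $2\sqrt H$, which proves the first formula in \eqref{new}. Finally,
\[
\frac1T\int_0^T\|2p(t)\psi-v^+\psi\|^2dt=\frac4T\int_0^T\|p\psi_t\|^2dt-2\operatorname{Re}\langle P_T\psi,v^+\psi\rangle+\|v^+\psi\|^2\to0 .
\]
Together with (ii), and the same argument for negative times, this proves the second formula.
\end{proof}

\section{Systems on a line and on a lattice}

Consider an essentially self-adjoint Jacobi matrix
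\[
(Jy)_n=a_{n-1}y_{n-1}+b_ny_n+a_ny_{n+1}\qquad(n\ge1,\ a_n>0,\ b_n\in\R),
\]
with $a_0=1$ and boundary condition $y_0=0$. Take $Y(n)=(y_n,-a_ny_{n+1})$ as Cauchy data, and use the base point $0$ in place of $1$. Then \eqref{green} holds with the backward difference in place of the derivative, and \eqref{exp} is unchanged. Put $\tau(R,E)=\sum_{1\le n\le R}|u_n|^2$. Let $\chi_R$ project onto the sites $n\le R$, and let $N_R$ count the zeros of the polynomial $\varphi_{\lfloor R\rfloor}(z)$.

One step of the recursion multiplies $(\alpha,\beta)$ by $I+i\zeta B_n$, where $B_n$ is the matrix in \eqref{sys} with $u=u_n$. Since $B_n^2=0$, this equals $e^{i\zeta B_n}$. The recursion is thus exactly \eqref{sys} with a piecewise constant $u$. Hence the proofs of Theorems \ref{main} and \ref{dos} and Corollary \ref{speed} apply without change.

Every limit point $N$ of $N_R/R$ now has mass at most one, so $|\{v\le c\}|\le\pi c$. Applying \eqref{sp} along subsequences gives, for every such $J$ and every $\psi\in\Hac$,
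\[
\limsup_{|t|\to\infty}\|\chi_{c|t|}\psi_t\|\le\sup_{|\Sigma|\le\pi c}\|\one_\Sigma(J)\psi\| ,
\]
where $\Sigma$ ranges over Borel sets. Letting $c\to0$ recovers the low-speed estimate of \cite{CL} for $J$.

\begin{theorem}\label{line}
Let $H$ be a Schr\"odinger operator on $\R$ with bounded potential, or a bounded Jacobi matrix on $\mathbb Z$. Suppose that both half-lines have density of states $N$. Then (i) and (ii) of Theorem \ref{two} hold, with a single operator $v^\pm$ for each sign. On the lattice, $2p$ is replaced by $i[H,x]$ and $H^1$ by $\ell^2$.
\end{theorem}

\begin{proof}
Let $\tilde H$ be the direct sum of the two half-line operators. Its resolvent differs from that of $H$ by finite rank, and it commutes with the function $\omega=\pm1$ that labels the half-lines. Repeat the proofs of (i) and (ii). On the lattice, $i[H,x_R-x]$ is uniformly bounded and supported in $|x|\ge R-1$, so \eqref{max} controls the error directly.
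\end{proof}

The hypothesis holds for almost every member of a bounded ergodic family, and for every almost periodic potential \cite{PF}. For all these operators, purely absolutely continuous spectrum therefore implies strong ballistic transport in the sense of \cite{DMY}. No reducibility, arithmetic condition or rate of periodic approximation is required.

\section{Discussion}

Slow transport with absolutely continuous spectrum is known to occur in several dimensions \cite{KL}. The following example shows that it can occur with a potential tending to zero. Thus central symmetry cannot simply be omitted from Theorem \ref{two}(iii).

\begin{proposition}
For $0<\delta<1/10$ there are a smooth $V$ on $\R^3$ tending to zero at infinity, a unit vector $\psi\in\Hac(-\Delta+V)$ with energy support in $[1,\infty)$, and times $L_n\to\infty$ such that $\|\one_{|x|>3\delta L_n}\psi_{L_n}\|\le2\delta$.
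\end{proposition}

\begin{proof}
We first construct weak mirrors in one dimension, using Pearson's idea of sparse barriers \cite{P}. By the Born approximation, a sufficiently narrow and low smooth bump has transmission probability $P_0(k)\le1/(1+c)$ on $[1,2]$, for some $c>0$. Add this bump at distance $d$ from a compactly supported barrier with transmission probability $P$. The new probability is $PP_0/|1-\rho e^{2ikd}|^2$, where $\rho(k)$ is continuous and $|\rho|^2=(1-P)(1-P_0)$. As $d\to\infty$, its integral over $[1,2]$ tends to
\[
\int_1^2\frac{PP_0}{1-|\rho|^2}\,dk\le\int_1^2\frac{P\,dk}{1+cP}\le\frac{\int_1^2P}{1+c\int_1^2P}.
\]
Iterating, we obtain $w\in C_c^\infty(\R)$ with both $\|w\|_\infty$ and $\int_1^2P$ as small as we wish.

Write $x=(x_1,y)$ with $y\in\R^2$. Choose unit vectors $g_0$ and $b$ with $\hat g_0\in C_c^\infty(1,1+\delta)$ and $\hat b\in C_c^\infty(\{q_1>0,\ |q|<\delta/2\})$, and put $b_t=e^{it\Delta_y}b$. Choose $\kappa\in C_c^\infty(\{y_1>0\})$, $0\le\kappa\le1$, equal to one near $\{2sq:\frac14\le s\le1,\ q\in\operatorname{supp}\hat b\}$. By nonstationary phase there is $C>4$ such that
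\begin{equation}\label{ns}
\begin{aligned}
\|(1-\kappa(y/L))b_t\|&=O(L^{-2}),&&t\in[L/4,L],\\
\|\kappa(y/L)b_t\|&=O((L+|t|)^{-2}),&&t\notin[L/C,CL].
\end{aligned}
\end{equation}

Suppose that $\hat g_{n-1}\in C_c^\infty(1,1+\delta)$ is given; for momenta in $(-1-\delta,-1)$, reflect the following step in $x_1$. Choose a mirror $w_n$ with $\|w_n\|_\infty\le1/n$ that transmits a part of $g_{n-1}$ of norm at most $2^{-n-1}\delta$. Let $\mathsf r_n$ be its reflection amplitude. For a large $L=L_n>4CL_{n-1}$, with $L_0=1$, put
\[
V_n=w_n(x_1-L)\kappa(y/L),\qquad\hat g_n(-k)=\mathsf r_n(k)e^{2ikL}\hat g_{n-1}(k).
\]
The free evolutions of $g_{n-1}$ and $g_n$ are concentrated at $x_1=2kt$ and $x_1=2L-2kt$, $1<k<1+\delta$, with rapidly decreasing tails. Let $\gamma_n(t)$ be the solution for the one-dimensional potential $w_n(x_1-L)$ with incoming state $g_{n-1}$. To the left of the mirror it is the sum of these two free waves, and to the right it is the transmitted wave.

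Define $\Psi(t)=\gamma_n(t)\otimes b_t$ on $[L_n/4,L_n)$, and $\Psi(t)=e^{it\Delta}(g_n\otimes b)$ on $[L_n,L_{n+1}/4)$. For $t<L_1/4$, put $\Psi(t)=e^{it\Delta}(g_0\otimes b)$. Let $V=\sum V_n$ and $H=-\Delta+V$.

By nonstationary phase, as $L_n\to\infty$ the jump of $\Psi$ at $L_n/4$ is $o(1)$, and the jump at $L_n$ is at most $2^{-n-1}\delta+o(1)$. The contribution of the $n$th mirror to $\int\|(i\partial_t-H)\Psi\|dt$, taken between the jumps, is also $o(1)$. On $[L_n/4,L_n]$ and outside $[L_n/C,CL_n]$ this follows from \eqref{ns}, whatever the later choices. At the remaining times, $\Psi$ is a free wave at distance of order $L_n$ from the mirror, so the integrand is $O(L_n^{-2})$.

Choose $L_n$ so large that these errors total at most $2^{-n}\delta$, that the supports of the $V_n$ are disjoint, and that $\|\one_{|x|>3\delta L_n}\Psi(L_n)\|\le\delta$. The last condition can be met because $\Psi(L_n)$ is concentrated in $|x_1|\le2\delta L_n$, $|y|\le\delta L_n$.

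By Duhamel's formula, $\psi=\lim_{t\to-\infty}e^{itH}e^{it\Delta}(g_0\otimes b)$ exists and $\|\psi_t-\Psi(t)\|\le\delta$ for all $t$. By the intertwining relation, $\psi$ has the spectral measure of $g_0\otimes b$ for $-\Delta$. This measure is absolutely continuous and supported in $[1,\infty)$.
\end{proof}

Our results complement those of \cite{E,DG}, which need no symmetry but require decay of the forces. We do not treat singular continuous states or three or more interacting particles, and we obtain no rate of convergence. We also do not know whether the time average in the second formula of \eqref{new} can be removed for every $V\to0$.

\section{Conclusion}

For a central force, the local time of an absolutely continuous state is measured by a quantity of the stationary theory, the dwell time of the region that the particle has crossed. This requires no decay of the interaction. When a density of states exists, the relation becomes $|t|\sim\pi N'(H)|x|$, and when the potential tends to zero it reduces to the classical $|t|\sim\mu|x|/|p|$.

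\end{document}
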